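\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\nn}{\mathbf n}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newtheorem*{theoremd}{Theorem D}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem*{sublemma}{Sublemma}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}

\begin{document}
\title[Equilibrium measures for billiards in higher dimensions]{Equilibrium measures for typical dispersing billiards in higher dimensions: uniqueness, mixing and periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For almost every smooth dispersing billiard with finite horizon on a flat torus of dimension three or higher, we prove that each H\"older potential has exactly one equilibrium measure, and that this measure is adapted and exponentially mixing. In particular, the collision map and the billiard flow have unique measures of maximal entropy. We deduce asymptotic formulas for the number of periodic orbits.
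\end{abstract}
\maketitle

\section{Introduction}
A particle bouncing elastically among convex obstacles is a basic mechanical model of chaos. The curvature of the obstacles makes the motion hyperbolic, while tangential collisions create discontinuities and unbounded derivatives. These singularities put the system outside the classical theory of equilibrium measures \cite{Bow}. In the plane, a substantial part of that theory has been recovered in recent years. In dimension three and higher, even the existence of a measure of maximal entropy for the collision map has remained open (see \cite[Sect.11]{ALP}).

We solve this problem for almost every table with finite horizon. Let $\mathbb T$ be the quotient of $\R^d$, $d\geq3$, by a lattice. A \emph{table} is a function $F\in C^\infty(\mathbb T)$, viewed as a periodic function on $\R^d$, such that:
\begin{itemize}
\item $0$ is a regular value, and the components of $\{F\leq0\}$, called \emph{scatterers}, are compact convex bodies with positive definite second fundamental form;
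\item (finite horizon) every line meets $\{F<0\}$.
\end{itemize}
Tables form an open subset of $C^\infty(\mathbb T)$, and they exist in every dimension \cite{HZ}. Let $\nn$ denote the outward unit normal of the scatterers, and set
$$M=\{(q,e)\colon q\in\mathbb T,\ F(q)=0,\ |e|=1,\ e\cdot\nn(q)\geq0\}.$$
The \emph{collision map} $T\colon M\to M$ sends an outgoing vector to the outgoing vector at the next contact with a scatterer, tangential or not. It preserves the Liouville measure $\mu_L$. Let $\tau\colon M\to\R$ be the length of the free flight, and $\mathcal S=T^{-1}\partial M\cup\partial M\cup T\partial M$ the singularity set.

Let $\mathcal H$ be the space spanned by $\tau$ and the H\"older continuous functions on $M$. An \emph{equilibrium measure} for $\varphi\in\mathcal H$ is a $T$-invariant Borel probability measure at which
$$P(\varphi)=\sup_\mu\left\{h(\mu)+\int\varphi\,d\mu\right\}$$
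is attained. Here $h(\mu)$ is the entropy, and all invariant Borel probability measures compete.

We say a property holds for \emph{almost every table} if each table admits a neighborhood $\mathcal U$ and a finite-dimensional space $V$ of trigonometric polynomials such that, on every translate of $V$, the tables in $\mathcal U$ without the property form a Lebesgue null set. Such a property is prevalent in the sense of \cite{HSY}, and it holds on a $C^\infty$ dense set.

\begin{theorema}
For almost every table, every $\varphi\in\mathcal H$ has a unique equilibrium measure $\mu_\varphi$, and $t\in\R\mapsto P(\varphi+t\psi)$ is real analytic for all $\varphi,\psi\in\mathcal H$. In particular, $T$ has a unique measure of maximal entropy.
\end{theorema}

The exceptional set does not depend on the potential, and the size of the potential is not restricted. All our theorems hold for the same tables, namely those with a \emph{pressure gap} (Definition \ref{gapdef}). We do not know whether the measure of maximal entropy is unique for the remaining tables.

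Earlier results on these questions concern the plane. Baladi and Demers \cite{BD} constructed a unique measure of maximal entropy under a condition of sparse recurrence to singularities, and Climenhaga and Day \cite{CD} removed that condition. Under conditions of the same kind, Demers and Korepanov \cite{DK} obtained polynomial mixing rates, Carrand \cite{Car} treated a class of piecewise H\"older potentials, and Baladi, Carrand and Demers \cite{BCD} treated the flow. These works count the pieces into which an unstable curve is cut, and rely on a linear bound for the local complexity of singularities. In higher dimensions the complexity can be exponential \cite{BT2}. There, the Liouville measure is ergodic for algebraic scatterers \cite{SC,BCST}, and exponentially mixing under a complexity assumption \cite{BT}.

The measures in Theorem A have the following geometric and statistical properties.

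\begin{theoremb}
For almost every table and every $\varphi\in\mathcal H$:
\begin{itemize}
\item[(1)] $\mu_\varphi$ is positive on nonempty open sets, and for some $a>0$ the $\varepsilon$-neighborhood of $\mathcal S$ has measure $O(\varepsilon^a)$. Hence $\mu_\varphi$ is adapted, i.e., $\log\operatorname{dist}(\cdot,\mathcal S)$ is integrable;
\item[(2)] H\"older continuous functions on $M$ have exponentially decaying correlations and satisfy the central limit theorem, possibly with zero variance.
\end{itemize}
\end{theoremb}

Our approach is the one which Senti and Takahasi \cite{ST} developed for the H\'enon map at its first bifurcation, building on \cite{BY,You}. They induce on a Cantor lattice of points which approach the tangency slowly, and show that the first return map is a countable full shift. They then count its branches, and show that measures which miss the lattice cannot be equilibrium measures. For us, grazing collisions play the role of the homoclinic tangency. Comparisons of a similar nature, between the entropy of a system and that of its constraints, appear in \cite{Buz}.

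In \cite{ST} the count comes from the proximity to a one-dimensional map. We have no small parameter, and obtain it by perturbing the table instead. A long itinerary is nearly grazing at its center only for an exponentially small set of tables. A first moment argument, as in the transversality method \cite{PS}, then shows that such itineraries are exponentially rare with respect to all potentials at once. The main difficulty is that a trajectory may return to the point of tangency and cancel the effect of a perturbation. We exclude this by analytic continuation in the curvature at two collision points. To obtain uniqueness we also connect any two non-grazing periodic orbits, on every table. This step is a variant of the local ergodicity argument of \cite{SC}, carried out with sets of finite perimeter.

Applying Theorem A to multiples of $\tau$ gives information on the flow.

\begin{theoremc}
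For almost every table, the billiard flow has a unique measure of maximal entropy, and this measure is Bernoulli.
\end{theoremc}

For $d\geq3$, the number of periodic points was known to have an exponential upper bound \cite{Sto}, and a lower bound of order $e^{h(\mu_L)n}$ when $\mu_L$ is mixing \cite{ALP}. We determine its asymptotics. Set $h_*=P(0)$, and let $h$ be the topological entropy of the flow.

\begin{theoremd}
For almost every table there exists $\eta>0$ such that
$$\#\{z\in M\colon T^nz=z\}=e^{h_*n}\left(1+O(e^{-\eta n})\right).$$
The number of prime periodic orbits of the flow with length at most $L$ is asymptotic to $e^{hL}/(hL)$ as $L\to\infty$.
\end{theoremd}

Sect.2 collects the results on countable Markov shifts that we use. In Sect.3 we prove that almost every table has a pressure gap, and build an inducing scheme for such tables. The theorems are deduced in Sect.4. Three computations are postponed to the Appendix.

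\section{Equilibrium measures and inducing schemes}
Let $X$ be a two-sided shift of finite type with shift map $\sigma$, and let $\Sigma\subset X$ be a subshift. For $\varphi\in C(X)$ and a word $w$ of length $|w|$, let $\varphi(w)$ be the supremum of $\sum_{i=0}^{|w|-1}\varphi\circ\sigma^i$ over the cylinder of $w$. Then $\varphi(ww')\leq\varphi(w)+\varphi(w')$, and the difference is bounded if $\varphi$ is H\"older continuous. The pressure of $\varphi|\Sigma$ is
\begin{equation}\label{pressure}
P_\Sigma(\varphi)=\inf_n\frac1n\log\sum_{|w|=n}e^{\varphi(w)},
\end{equation}
where $w$ runs over the words of $\Sigma$. The infimum is also the limit, and it equals the maximum of $h(\nu)+\int\varphi\,d\nu$ over invariant measures on $\Sigma$ \cite{Bow}.

\begin{definition}
An \emph{inducing scheme} $(\Lambda,S)$ consists of a Borel set $\Lambda\subset\Sigma$ and a countable set $S$ of words of length at least $2$ with the following property. The points which visit $\Lambda$ infinitely often in both time directions are exactly the bi-infinite concatenations of words in $S$, and the visits occur exactly at the junctions.
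\end{definition}

The associated \emph{tower} is the Markov shift on a bouquet of loops, with one loop of length $|J|$ for each $J\in S$. It embeds in $\Sigma$. Invariant measures carried by it are called \emph{liftable}. An ergodic measure is liftable if and only if it charges $\Lambda$. Let $P_L(\varphi)$ be the supremum of $h(\nu)+\int\varphi\,d\nu$ over liftable measures.

\begin{prop}[\cite{Sar,CS}]\label{tower}
Assume $\gcd\{|J|\colon J\in S\}=1$. Let $\varphi$ be H\"older continuous on $X$, with $P_L(\varphi)=0$ and $\sum_{J\in S}e^{\varphi(J)+\eta|J|}<\infty$ for some $\eta>0$. Then:
\begin{itemize}
\item[(a)] exactly one liftable measure attains $P_L(\varphi)$. It is positive on cylinders of the tower, and gives weight $O(e^{\varphi(J)})$ to the cylinder of the loop $J$;
\item[(b)] for this measure, H\"older continuous functions on $X$ have exponentially decaying correlations and satisfy the central limit theorem;
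\item[(c)] for H\"older continuous $\psi$, $t\mapsto P_L(\varphi+t\psi)$ is real analytic near $0$.
\end{itemize}
\end{prop}

We indicate how to read this from the references. By Sinai's lemma \cite{Bow} we may assume that $\varphi$ depends only on the future. Its Gurevich pressure on the tower is $0$ by \cite{Sar}. So the induced potential of $\varphi+t$ has nonnegative pressure for all $t>0$. This pressure increases strictly with $t$ and is finite at $t=\eta$. Hence the discriminant is positive, and \cite[Theorems 1.1 and 2.1]{CS} apply. Correlations of two-sided observables are handled as usual, by approximation with functions of finitely many coordinates.

\begin{prop}[\cite{LLS,BCKM}]\label{flow}
In Proposition \ref{tower}, let $\varphi=-hr$ with $h>0$ and $r>0$. Assume that the periods of the suspension flow over the tower with roof $r$ do not lie in a cyclic subgroup of $\R$. Then its measure of maximal entropy is Bernoulli. If moreover $\#\{J\in S\colon|J|\leq n\}$ has a positive exponential growth rate, then the number of its prime periodic orbits of period at most $L$ is asymptotic to $e^{hL}/(hL)$.
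\end{prop}

The first assertion is in \cite[Sect.4 and 5]{LLS}. The second is \cite[Corollary 1.1]{BCKM} for the induced roof on $S^{\mathbb N}$. The weak entropy gap required there says that the critical exponent of $\sum_Je^{-sr(J)}$ lies in $(0,h)$, which is the case.

Measures which are not liftable will be controlled by the next lemma.

\begin{lemma}\label{smb}
Let $\mathcal W$ be a set of words with $\sum_{w\in\mathcal W}e^{\varphi(w)+\eta|w|}<\infty$, and let $\nu$ be ergodic. If, with positive probability, the word $w_n(x)$ formed by the first $n$ letters of $x$ lies in $\mathcal W$ for infinitely many $n$, then $h(\nu)+\int\varphi\,d\nu\leq-\eta$.
\end{lemma}
\begin{proof}
Otherwise the theorems of Birkhoff and Shannon--McMillan--Breiman give $\nu[w_n(x)]\leq e^{\varphi(w_n(x))+\eta n}$ for almost every $x$ and all large $n$. This contradicts the Borel--Cantelli lemma.
\end{proof}

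\section{Construction of inducing scheme}
We state the two main propositions in Sect.\ref{statement}. After geometric estimates in Sect.\ref{taut}, we prove the first one in Sect.\ref{exclusion}. The second one occupies Sect.\ref{connect}--\ref{count}. The letters $C,c$ stand for positive constants which may change from line to line.

\subsection{Pressure gap and inducing scheme}\label{statement}
Fix a table, and let $\tau_{\min}$ be the least distance between two scatterers. A \emph{letter} is an ordered pair of distinct scatterers at distance at most $1+\sup\tau$, modulo the lattice. We keep the same finite alphabet for nearby tables. Let $X$ be the shift of finite type formed by the sequences $x=(B_i)_{i\in\Z}$ of scatterers, modulo the lattice, whose consecutive pairs are letters. Write $x[a,b]$ for the word $(B_a,\dots,B_b)$, of length $b-a$.

A \emph{polygon} with a given word is a choice of vertices $q_i\in B_i$. Its \emph{side $i$} is $[q_i,q_{i+1}]$, with length $\tau_i$ and unit direction $e_i$. It is \emph{taut} if at each inner vertex
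$$e_i-e_{i-1}=\lambda_i\nn(q_i),\qquad\lambda_i\geq0,$$
where $\lambda_i=0$ if $q_i$ is interior to $B_i$. Since length is convex, a finite polygon is taut if and only if it is shortest among those with the same word and endpoints. Passing to limits, every element of $X$ carries a taut polygon.

A \emph{trajectory} is a taut polygon which avoids the interiors of all scatterers. Thus $\lambda_i/2$ is the cosine of the angle of reflection, and a tangential contact may or may not be listed as a vertex. Let $\Sigma\subset X$ be the subshift of the sequences which carry a trajectory. The \emph{margin} of a taut polygon at side $i$ is
$$m_i=\min\left\{\lambda_i,\ \lambda_{i+1},\ \text{the distance from side $i$ to the scatterers other than }B_i,B_{i+1}\right\}.$$
A taut polygon with all margins positive is a trajectory, which we call \emph{regular}. The trajectory $p_0$ of period two along a segment of length $\tau_{\min}$ is regular.

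\begin{lemma}\label{close}
There exist $C>0$ and $\theta\in(0,1)$, uniform for nearby tables, such that the following holds. If a trajectory and a taut polygon have the same word on $[i-n,i+1+n]$, $n\geq1$, then their values of $q_i,q_{i+1},e_i,m_i$ differ by at most $C\theta^n$.
\end{lemma}

In particular, each $x\in\Sigma$ carries exactly one trajectory, with which we identify it. We embed $(M,T)$ in $(\Sigma,\sigma)$ by listing all contacts. The image contains all regular trajectories. Set $\vartheta=\sqrt\theta$.

\begin{definition}\label{gapdef}
A word of length $2n+1$ is \emph{critical}, of \emph{radius} $n$, if it carries a trajectory whose margin at the central side is at most $\vartheta^n$. The table has a \emph{pressure gap} if, for some choice of $\theta$ in Lemma \ref{close}, there exists $\beta>0$ such that for all $\varphi\in C(X)$,
\begin{equation}\label{gap}
\varlimsup_{n\to\infty}\frac1{2n+1}\log\sum_{w\text{ critical of radius }n}e^{\varphi(w)}\leq P_\Sigma(\varphi)-\beta.
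\end{equation}
\end{definition}

\begin{prop}\label{typical}
Almost every table has a pressure gap.
\end{prop}

\begin{prop}\label{scheme}
Assume the table has a pressure gap, and let $\varphi$ be H\"older continuous on $X$ with $P_\Sigma(\varphi)=0$. For every large integer $N$ there exist an inducing scheme $(\Lambda,S)$ and $\eta>0$ such that:
\begin{itemize}
\item[(P1)] {\rm(Slow recurrence)} in any element of the tower, the sides belonging to a word $J\in S$ have margin greater than $\vartheta^{N+|J|}$;
\item[(P2)] {\rm(Combinatorics)} $S$ is invariant under time reversal, contains a period $J_0$ of $p_0$, and contains a word of odd length;
\item[(P3)] {\rm(Density)} any given regular periodic trajectory lies in the closure of the tower, provided $N$ is large enough;
\item[(P4)] {\rm(Tail)} $\sum_{J\in S}e^{\varphi(J)+\eta|J|}<\infty$, and $\#\{J\in S\colon|J|\leq n\}$ has a positive exponential growth rate;
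\item[(P5)] {\rm(Liftability)} every ergodic $\nu$ on $\Sigma$ with $h(\nu)+\int\varphi\,d\nu>-\eta$ is liftable;
\item[(P6)] {\rm(Periodic points)} the sum of $e^{\varphi(x[0,n])}$ over all $x=\sigma^nx\in\Sigma$ outside the tower is $O(ne^{-\eta n})$.
\end{itemize}
\end{prop}

\subsection{Comparison of taut polygons}\label{taut}
There is $\kappa>0$ such that $\nn(q)\cdot(q-q')\geq\kappa|q-q'|^2$ for any scatterer $B$, $q\in\partial B$ and $q'\in B$. By the finite horizon, there are $n_0$ and $\lambda_*>0$ such that among any $n_0$ consecutive vertices of a trajectory one has $\lambda_j\geq\lambda_*$. These constants are uniform for nearby tables.

Let $x$ be a trajectory and $y$ a taut polygon with the same word. Mark the data of $y$ with tildes, and set
$$u_j=q_j-\tilde q_j,\quad f_j=e_j-\tilde e_j,\quad a_j=f_{j-1}\cdot u_j,\quad b_j=f_j\cdot u_j.$$
We have $b_j-a_j=(\lambda_j\nn(q_j)-\tilde\lambda_j\nn(\tilde q_j))\cdot u_j$ and $a_{j+1}-b_j=(\tau_j+\tilde\tau_j)|f_j|^2/2$. Hence
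\begin{equation}\label{energy}
b_j-a_j\geq\kappa\lambda_j|u_j|^2,\qquad a_{j+1}-b_j\geq\tau_{\min}|f_j|^2.
\end{equation}
If $\lambda_j\geq\lambda_*$, then $|b_j|\leq|f_j||u_j|\leq C(a_{j+1}-a_j)$, and so $|a_j|$ and $|a_{j+1}|$ obey a bound of the same form. Since $(a_j)$ is nondecreasing, there is $\theta\in(0,1)$ such that its positive and negative parts satisfy
\begin{equation}\label{contract}
a_j^+\leq C\theta^{4k}a_{j+k}^+,\qquad a_{j+k}^-\leq C\theta^{4k}a_j^-\qquad(k\geq0).
\end{equation}

\begin{lemma}\label{side}
Let $I=[i-n_0,i+1]$ or $I=[i,i+1+n_0]$. Suppose that a trajectory $x$ and a taut polygon $y$ have the same word on $I$, that $\lambda_j|u_j|^2\leq\zeta^2$ for $j\in I$, and that $|f_j|\leq\zeta$ for all sides with an endpoint in $I$. Then $|u_i|^2,|u_{i+1}|^2\leq C\zeta$. Moreover, there is a constant $C_1$ such that $m_i(x)>C_1\zeta$ implies $m_i(y)>0$.
\end{lemma}
\begin{proof}
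Let $\Pi_j$ be the orthogonal projection to $e_j^\perp$. At some vertex in $I$ we have $\lambda_j\geq\lambda_*$, and so $|u_j|\leq C\zeta$. Along $I$,
$$|\Pi_ju_j-\Pi_{j-1}u_j|\leq\lambda_j|u_j|\leq2\zeta,\qquad|\Pi_j(u_{j+1}-u_j)|\leq\tilde\tau_j|f_j|\leq C\zeta.$$
Hence all these projections are $O(\zeta)$. The first claim follows from $\kappa|u_j|^2\leq\nn(q_j)\cdot u_j\leq|\Pi_ju_j|+\lambda_j|u_j|$.

If $m_i(x)>C_1\zeta$ with $C_1$ large, then $\zeta$ is small and $\tilde\lambda_i,\tilde\lambda_{i+1}>0$. Each point of side $i$ of $y$ lies within $C\zeta$ of side $i$ of $x$, or within $C\sqrt\zeta<\tau_{\min}$ of $q_i$ or $q_{i+1}$. So this side meets no other scatterer.
\end{proof}

\begin{proof}[Proof of Lemma \ref{close}]
The numbers $a_j$ are bounded. By \eqref{contract}, $|a_j|\leq C\theta^{4n}$ for $|j-i|\leq n_0+3$. By \eqref{energy}, Lemma \ref{side} applies with $\zeta=C\theta^{2n}$.
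\end{proof}

In the next lemma it is essential that the condition on the margins is linear in $\zeta$.

\begin{lemma}\label{kink}
For each compact $K\subset\operatorname{int}M$ there exists $C_K$ with the following property. Let $z,z'\in K$ lie on the same scatterer, at distance at most $\zeta$, and suppose both satisfy $m_i>C_K\zeta\theta^{|i|}$ for all $i\in\Z$. Then the sequence of scatterers which follows $z$ for $i\leq0$ and $z'$ for $i\geq0$ carries a regular trajectory.
\end{lemma}
\begin{proof}
Let $y$ be a taut polygon for this sequence. Compare it with $z$ on the left, and with $z'$ on the right, using primes for the latter. By \eqref{contract}, $a_j\geq0$ for $j\leq0$ and $b'_0\leq a_j'\leq0$ for $j\geq1$. Set $E=b_0-b_0'$. Then \eqref{energy} gives $a_0\leq E$, $|b'_0|\leq E$ and $|u_0|^2+|f_0'|^2\leq CE$, where $C$ depends on $K$. On the other hand,
$$E=(f_0-f_0')\cdot u_0+f_0'\cdot(u_0-u_0')\leq C\zeta\sqrt E.$$
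So $E\leq C\zeta^2$. By \eqref{energy} and \eqref{contract}, Lemma \ref{side} applies at side $i$ with $C\zeta\theta^{|i|}$ in place of $\zeta$. For $i<0$ we use $z$ and the first choice of $I$, and for $i\geq0$ we use $z'$ and the second.
\end{proof}

\subsection{Exclusion of parameters}\label{exclusion}
Fix a table $F$, and let $\omega,\omega_1\in C^\infty(\mathbb T)$ be small. Let $x$ be a trajectory of $F+\omega_1$, with normals $\nn_i$. Given small vectors $\xi_i\in\nn_i^\perp$, move $q_i+\xi_i$ in the direction of $\nn_i$ to the hypersurface $\{F+\omega=0\}$. The resulting polygon obeys the reflection law if and only if
$$\mathcal R_i(\xi,\omega):=\Pi_i\left(\tilde e_i-\tilde e_{i-1}+2(\tilde e_{i-1}\cdot\tilde\nn_i)\tilde\nn_i\right)=0\quad\text{for all }i.$$
These equations are smooth even at grazing vertices. Their solutions are allowed to cross scatterers. The linearization $\mathcal A=\partial_\xi\mathcal R(0,\omega_1)$ is block tridiagonal, and involves the shape operators $\mathcal K_i>0$ at $q_i$. The next lemma is proved in Appendix A1.

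\begin{lemma}\label{inverse}
The operator $\mathcal A$ is invertible on $\ell^\infty$, and the blocks of its inverse satisfy $\|(\mathcal A^{-1})_{ij}\|\leq Ce^{-c|i-j|}$, uniformly in $x$ and $\omega_1$. The same holds, with the same constants, for its restrictions to finite intervals of indices, and after each $\mathcal K_i$ is replaced by $\mathcal K_i+s_i\mathrm{Id}$ for any bounded sequence $s_i\geq0$.
\end{lemma}

By the implicit function theorem there are $\varepsilon_0>0$ and a convex neighborhood $\mathcal U$ of $0$ in $C^\infty(\mathbb T)$ such that, for $\omega,\omega_1\in\mathcal U$, the equation $\mathcal R(\xi,\omega)=0$ has exactly one solution with $\|\xi\|_\infty\leq\varepsilon_0$. Denote the corresponding polygon by $x(\omega)$. Its derivatives of order $k$ in $\omega$ are bounded in terms of $C^{k+2}$ norms, uniformly in $x$.

Let $x'$ be a trajectory of another table in $F+\mathcal U$, with the same word as $x$ on $[-n,n+1]$. If $\mathcal U$ is small enough, then for all $\omega\in\mathcal U$,
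\begin{equation}\label{shadow}
\text{the vertices $-1,0,1,2$ of $x(\omega)$ and $x'(\omega)$ differ by at most }Ce^{-cn}.
\end{equation}
Indeed, a limit of trajectories of tables converging to $F$ is a trajectory of $F$. So Lemma \ref{close} and compactness give $n_1$ such that $x'(\omega)$ is $\varepsilon_0$-close to $x$ on $[-n+n_1,n-n_1]$. On this interval the difference of the two solutions is annihilated by a tridiagonal operator close to $\mathcal A$. Extend that operator by $\mathcal A$. Its inverse decays exponentially by a Neumann series, and cutting off the difference outside the interval gives \eqref{shadow}.

The margin $m_0(x)$ can be small for finitely many reasons, which we call \emph{types}. To each we attach a smooth function $G_x(\omega)$ of the polygon $x(\omega)$. If $\lambda_j$ is small, $j=0,1$, it is the signed quantity $2\tilde e_j\cdot\tilde\nn_j$. If side $0$ passes near a third scatterer $B$, it is the minimum of $F+\omega$ over the part of that side near $B$. The next lemma is proved in Appendix A2.

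\begin{lemma}\label{flat}
Let $x$ be a trajectory of $F$ with $G_x(0)=0$. There exist a trigonometric polynomial $\chi$ and $k\geq1$ such that $\partial_\chi^kG_x(0)\neq0$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{typical}]
For each type, the trajectories in Lemma \ref{flat} form a compact set. Suppose that trajectories $x_j$ of tables converging to $F$ converge to such an $x$, and that $\omega_j\to0$. By \eqref{shadow} and the bounds on higher derivatives, $\partial_\chi^kG_{x_j}(\omega_j)\to\partial_\chi^kG_x(0)$. Hence, after shrinking $\mathcal U$, there are finitely many pairs $(\chi,k)$ and $c>0$ with the following property. If $x$ is a trajectory of a table in $F+\mathcal U$ and $m_0(x)\leq c$, then the function $G_x$ of the corresponding type satisfies $|\partial_\chi^kG_x|\geq c$ throughout $\mathcal U$ for one of these pairs.

Let $V$ be the span of these polynomials, and $W$ the intersection of $\mathcal U$ with a translate of $V$. Fix a word $w$ of length $2n+1$, with $n$ large, and a type. Consider the set of $\omega\in W$ for which $w$ is critical through this type. If it is nonempty, choose a trajectory $x$ which realizes this for one of its elements. By \eqref{shadow}, $|G_x|\leq C(\vartheta^n+e^{-cn})$ on the whole set. Recall that if $|g^{(k)}|\geq c$ on an interval, then $\{|g|\leq t\}$ has length at most $C_k(t/c)^{1/k}$. Applying this on lines parallel to $\chi$, we find $\beta>0$ such that for all $w$,
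\begin{equation}\label{small}
\operatorname{Leb}\{\omega\in W\colon w\text{ is critical for }F+\omega\}\leq Ce^{-\beta|w|}.
\end{equation}

Fix $\varphi\in C(X)$. For $U$ in a countable base of $W$, define $P_U(\varphi)$ as in \eqref{pressure}, using all words which carry a trajectory for some $\omega\in U$. By \eqref{small}, for $s>P_U(\varphi)-\beta$,
$$\int_U\ \sum_{w\text{ critical for }F+\omega}e^{\varphi(w)-s|w|}\,d\omega<\infty.$$
So for almost every $\omega$, the left side of \eqref{gap} is at most $\inf_{U\ni\omega}P_U(\varphi)-\beta$. For fixed $n$ and small $U\ni\omega$, the words of length $n$ counted for $U$ are exactly those of $F+\omega$. By \eqref{pressure}, the infimum is therefore $P_\Sigma(\varphi)$ for that table. This proves \eqref{gap} almost everywhere for a countable dense set of $\varphi$. Both sides are $1$-Lipschitz in the uniform norm, so it holds for all $\varphi$.
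\end{proof}

\subsection{Connections between periodic trajectories}\label{connect}
In this subsection the table is arbitrary. Write $x\to x'$ if some regular trajectory has the same letters as $x$ far to the left, and the same letters as an even shift of $x'$ far to the right.

\begin{prop}\label{hetero}
For all regular periodic trajectories $p,p'$ we have $p\to p'$.
\end{prop}

For a regular trajectory $x$, let $\varrho_i$ be the least $n\geq1$ such that every taut polygon with word $x[i-n,i+1+n]$ has $m_i>0$. Call this interval the \emph{window} of side $i$. Lemma \ref{close} gives $\varrho_i\leq C+C|\log m_i|$. A vertex $j$ is an \emph{$R$-cut} if the windows of all sides $i<j$ lie in $(-\infty,j+R]$, and those of all sides $i\geq j$ lie in $[j-R,\infty)$. Its \emph{label} is $x[j-R,j+R]$. Splicing two trajectories at $R$-cuts with the same label preserves all windows, and so produces a regular trajectory.

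Call $x$ \emph{good} if $\varrho_i=o(|i|)$ and, for some $R$ and some label, the even $R$-cuts with that label are unbounded above and below. Regular periodic trajectories are good. The lines within distance $\varepsilon$ of a tangency have measure $O(\varepsilon)$, so
\begin{equation}\label{liouville}
\mu_L\{m_0\leq\varepsilon\}\leq C\varepsilon.
\end{equation}
Hence $\varrho_0$ is integrable, and by Poincar\'e recurrence $\mu_L$-almost every point is good. Repeating the word between two distant cuts with the same label, we see that \emph{regular periodic points are dense in $M$}.

The relation $\to$ is transitive on good trajectories. Indeed, if $x\to x'\to x''$, then the far right cuts of $x'$ are cuts of the first connection, and its far left cuts are cuts of the second, so the two can be spliced. Call $x,x'$ equivalent if $x\to x'$ and $x'\to x$. Good trajectories with the same recurrent label are equivalent. So there are countably many classes. They are measurable and $T^2$-invariant, and $T$ permutes them modulo null sets.

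\begin{lemma}\label{oneclass}
One class has full Liouville measure.
\end{lemma}
\begin{proof}
Let $E$ be a class. By \eqref{liouville}, the points which violate the condition on the margins in Lemma \ref{kink} have measure $O(\zeta)$. Hence, in a chart compactly contained in $\operatorname{int}M$, a translation by $\zeta$ changes $1_E$ by $O(\zeta)$ in $L^1$. So $E$ has locally finite perimeter. Write its distributional derivative with respect to $\mu_L$ as $\alpha\nu_E$, where $\nu_E$ is a Radon measure on $\operatorname{int}M$ and $\alpha$ is a unit covector field. We use two standard facts \cite[Chapter 3]{AFP}: $\nu_E$ vanishes on submanifolds of codimension two, and on a smooth hypersurface $\alpha$ is $\nu_E$-almost everywhere conormal. We show that $\nu_E=0$.

Identify tangent vectors with transversal Jacobi fields $Y$ along the trajectory. By the linearized forms of \eqref{energy} and \eqref{contract}, $Y\cdot\dot Y$ is nondecreasing, and a field vanishing at the $j$-th collision is exponentially contracted up to that time.

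Let $K=\{\lambda_0\geq\lambda_*\}\subset M$, and let $A_j$ be the set of $z$ with regular future and $T^jz\in K$. Near such points $T^j$ is a diffeomorphism preserving $\mu_L$, so
$$\int_{A_j}\|\alpha\circ DT^{-j}\|\,d\nu_E\leq\nu_E(K)+\nu_{TE}(K).$$
A point with regular future lies in one of any $n_0$ consecutive sets $A_j$. By Fatou's lemma, for $\nu_E$-almost every such point the integrand is bounded along a subsequence of these times. Hence $\alpha$ vanishes on a limit $L^s$ of the $(d-1)$-dimensional spaces of fields vanishing at the $j$-th collision. On $L^s$ we have $Y\cdot\dot Y\leq0$ throughout the future. Likewise, at almost every point with regular past, $\alpha$ vanishes on a $(d-1)$-dimensional space $L^u$ on which $Y\cdot\dot Y\geq0$ throughout the past. There are three cases.

If the whole orbit is regular, then $L^s\cap L^u=0$ by the linearization of \eqref{energy}, contradicting $\alpha\neq0$. So these points are $\nu_E$-null.

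Suppose the past is regular and the future is not. Such points lie on countably many smooth hypersurfaces, with conormal $Y\mapsto\nn\cdot Y(t_*)$, where $t_*$ is the time of the first tangency and $\nn$ is the normal there. On $L^u$ the norm $|Y|$ is nondecreasing, so $Y\mapsto Y(t_*)$ is an isomorphism. Thus the conormal does not vanish on $L^u$, and these points are $\nu_E$-null. The same holds with past and future exchanged.

Finally, suppose there are tangencies in both directions. The two conormals are independent, as one sees on the fields vanishing at the last tangency in the past. So these points lie on countably many submanifolds of codimension two.

Therefore $\nu_E=0$, and the component of $M$ over a scatterer $B$ lies almost entirely in one class $E(B)$. A regular flight from $B$ to $B'$ gives $E(B')=TE(B)$. Choose a line tangent to exactly one scatterer $B'$, and let $B,B''$ be the scatterers which it meets just before and after. Perturbing it gives regular flights from $B$ to $B'$, from $B'$ to $B''$, and from $B$ to $B''$. Hence $TE(B)=E(B)$. If the scatterers are divided into two nonempty periodic families, a shortest segment between the families is a regular flight. So all $E(B)$ coincide.
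\end{proof}

The next lemma is proved in Appendix A3.

\begin{lemma}\label{basin}
For every regular periodic $p$, we have $p\to z$ for all $z$ in a set of positive Liouville measure.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{hetero}]
Lemma \ref{basin} and its time reversal give $z,z'$ in the class of full measure with $p\to z$ and $z'\to p'$. Use transitivity.
\end{proof}

\subsection{The lattice $\Lambda$}\label{lattice}
Take $N$ so large that $C\theta^n\leq\vartheta^n$ for $n\geq N$, with $C$ from Lemma \ref{close}. For $x\in\Sigma$, a \emph{critical interval} is an interval $[i-n,i+1+n]$ with $n\geq N$ on which the word of $x$ is critical. It stays critical when $n$ is decreased to any value at least $N$. By Lemma \ref{close}, for $n\geq N$:
\begin{itemize}
\item[(i)] if the interval is critical, then $m_i(x)\leq2\vartheta^n$;
\item[(ii)] if it is not, then $m_i>\vartheta^n$ for every trajectory with that word, and $m_i>0$ for every taut polygon with that word.
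\end{itemize}
A vertex $j$ is \emph{free} if it is interior to no critical interval. This is our condition of slow recurrence: it forces $m_i>\vartheta^{N+|i-j|}$ for all $i$. The \emph{state} of a free vertex is $x[j-N,j+N]$. For large $N$ all vertices of $p_0$ are free. Set $v=p_0[-N,N]$ and
$$\Lambda=\{x\in\Sigma\colon\text{the vertex $0$ is free and has state }v\}.$$

Form a directed graph $\mathcal G$ on the finite set of states. For any $x\in\Sigma$ and consecutive free vertices $a<b$, regard $x[a-N,b+N]$ as an edge from the state of $a$ to that of $b$, with \emph{core} $x[a,b]$. Consecutive edges of a path overlap in a state, so a bi-infinite path defines an element of $X$.

\begin{lemma}\label{markov}
The sequence $y$ defined by a bi-infinite path is a regular trajectory, and its free vertices are exactly the junctions of the cores.
\end{lemma}
\begin{proof}
Consider an edge $x[a-N,b+N]$ of the path and a side $a\leq i<b$. Set
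$$n_i=\max\{N,\ 1+\min(i-a,\,b-i-1)\}.$$
The interval of radius $n_i$ about side $i$ lies in $[a-N,b+N]$, and has $a$ or $b$ in its interior. So it is not critical for $x$. By (ii), a taut polygon for $y$ has $m_i>0$. Thus $y$ is regular, and $m_i(y)>\vartheta^{n_i}$.

The critical intervals of $y$ about side $i$ have radius less than $n_i$. So they lie in $[a,b]$, and are the same as those of $x$. Hence the junctions are free. Each vertex strictly between $a$ and $b$ is interior to a critical interval of $x$, which lies in $[a,b]$. So it is not free for $y$.
\end{proof}

Let $S$ be the set of words obtained by joining the cores along first return loops at $v$. By Lemma \ref{markov}, $(\Lambda,S)$ is an inducing scheme, and its proof gives (P1).
\medskip

\noindent{\it Proofs of (P2) and (P3).}
Cycles of $\mathcal G$ define regular periodic trajectories. A connection between two of them, given by Proposition \ref{hetero}, has margins bounded below. By (i) its critical intervals have bounded length. So far to the left and to the right it has the same free vertices and states as the two periodic trajectories, and it defines a path from one cycle to the other. Hence all cycles lie in the strongly connected component $\mathcal G_0$ of $v$.

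A given regular periodic trajectory has only free vertices when $N$ is large. It is then a cycle in $\mathcal G_0$, which proves (P3). The connection $p_0\to\sigma p_0$ gives a loop at $v$ of odd total length, so some $J\in S$ has odd length. The other claims in (P2) are clear from the construction. \qed

\subsection{Proofs of (P4)--(P6)}\label{count}
Set $\eta_0=\beta/10$. Let $\mathcal C$ be the set of words of $\Sigma$ in which at least one fifth of the sides are covered by critical intervals with disjoint interiors. We claim that for large $N$,
\begin{equation}\label{covered}
\sum_{w\in\mathcal C}e^{\varphi(w)+\eta_0|w|}<\infty.
\end{equation}
Write $w=g_0w_1g_1\cdots w_kg_k$ with $w_j$ critical and $\sum|w_j|\geq|w|/5$. Then $|w|\leq9\sum|w_j|-\sum|g_j|$. So the sum is at most $\sum_kZ^{k+1}\varepsilon_N^k$, where
$$Z=\sum_{g\text{ word of }\Sigma}e^{\varphi(g)-\eta_0|g|},\qquad\varepsilon_N=\sum_{w\text{ critical of radius }\geq N}e^{\varphi(w)+9\eta_0|w|}.$$
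Here $Z$ is finite and independent of $N$, while $\varepsilon_N\to0$ by \eqref{gap}. This proves \eqref{covered}.

We shall use that any finite family of intervals has a subfamily with disjoint interiors which covers at least half of its union. In particular, every core of length at least $2$ belongs to $\mathcal C$.
\medskip

\noindent{\it Proof of (P4).}
Let $A_k(s)$ be the sum of $e^{\varphi(w)+s|w|}$ over the paths with $k$ edges in $\mathcal G_0$ which avoid $v$, where $w$ is the word of the path. It is submultiplicative in $k$, and finite for $s\leq\eta_0$ by \eqref{covered}.

For $s<0$, the corresponding sum over all loops at $v$ converges, because $P_\Sigma(\varphi)=0$. Loops are free concatenations of words in $S$, and $\varphi(\cdot)$ is additive up to a constant at each junction. Hence $\sum_Je^{\varphi(J)+s|J|}$ is bounded uniformly in $s<0$, and so is finite at $s=0$.

Every path counted in $A_k$ extends to a first return loop by adding shortest paths from and to $v$, and this extension is boundedly many to one. Therefore $\sum_kA_k(0)<\infty$, and $A_k(0)<1$ for some $k$. By continuity $A_k(\eta)<1$ for some $\eta\in(0,\eta_0)$, and so
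\begin{equation}\label{avoid}
\sum_kA_k(\eta)<\infty.
\end{equation}
A first return loop consists of at most two edges and a path avoiding $v$. Thus \eqref{covered} and \eqref{avoid} give the tail estimate.

For the growth rate, fix one admissible value of $N$ and a word $J_1\neq J_0$ of its scheme. The concatenations of $J_1$ and $J_1J_0$ form a subshift of positive entropy with dense periodic points. It does not contain $p_0$, and its margins are bounded below. For all large $N$ its words are therefore paths in $\mathcal G_0$ which avoid $v$. They extend to exponentially many elements of $S$. \qed
\medskip

\noindent{\it Proof of (P5).}
Let $\nu$ be ergodic with $\nu(\Lambda)=0$. If the vertex $0$ is free with positive probability, then almost every sequence is a path in $\mathcal G_0$ avoiding $v$. Apply Lemma \ref{smb} with \eqref{avoid}.

Otherwise, almost surely every side lies in a critical interval. Choose $n'$ so that side $0$ lies in one of radius at most $n'$ with probability greater than $1/2$. By the ergodic theorem, $x[0,n]\in\mathcal C$ for almost every $x$ and all large $n$. Apply Lemma \ref{smb} with \eqref{covered}. \qed
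\medskip

\noindent{\it Proof of (P6).}
Let $x=\sigma^nx$ lie outside the tower, with $n$ large. If $x$ has a free vertex, then a cyclic permutation of $x[0,n]$ is the word of a path in $\mathcal G_0$ avoiding $v$. Suppose it has none. If some critical interval has radius at least $n/8$, shrink the radius to $\lceil n/8\rceil$. This shows that a cyclic permutation of $x[0,n]$ belongs to $\mathcal C$. If all radii are less than $n/8$, the critical intervals inside $[0,n]$ cover at least $n/2-2$ sides, and $x[0,n]\in\mathcal C$. Now use \eqref{covered} and \eqref{avoid}. \qed

\section{Proofs of the theorems}
By Proposition \ref{typical} we may assume that the table has a pressure gap. By Lemma \ref{close}, each $\varphi\in\mathcal H$ defines a H\"older continuous function on $\Sigma$, where $\tau$ is read as the length of side $0$. We extend it to a H\"older continuous function on $X$, keeping $\tau$ positive.

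\subsection{Uniqueness of equilibrium measures}
\begin{proof}[Proof of Theorem A]
Subtracting a constant, assume $P_\Sigma(\varphi)=0$, and take a scheme from Proposition \ref{scheme}. Equilibrium measures on $\Sigma$ exist, and their ergodic components are liftable by (P5). Hence $P_L(\varphi)=0$. By (P2), (P4) and Proposition \ref{tower}(a), there is exactly one equilibrium measure on $\Sigma$. By (P1) it is carried by regular trajectories, so it is a $T$-invariant measure $\mu_\varphi$. Since $(M,T)$ embeds in $(\Sigma,\sigma)$, we get $P(\varphi)=P_\Sigma(\varphi)$, and $\mu_\varphi$ is the only equilibrium measure on $M$.

If $|t|\sup|\psi|<\eta/2$, the equilibrium measure for $\varphi+t\psi$ is liftable to the same scheme by (P5). So $P(\varphi+t\psi)=P_L(\varphi+t\psi)$, which is analytic near $0$ by Proposition \ref{tower}(c). Since $\varphi$ is arbitrary, analyticity holds on $\R$.
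\end{proof}

\subsection{Geometric and statistical properties}
\begin{proof}[Proof of Theorem B]
The measure $\mu_\varphi$ does not depend on $N$. By (P3) and Proposition \ref{tower}(a), its support contains all regular periodic points. These are dense, as we saw in Sect.\ref{connect}. By (P1) and (P4),
$$\mu_\varphi\{m_0\leq\vartheta^{N+n}\}\leq C\sum_{|J|\geq n}|J|e^{\varphi(J)}\leq Ce^{-\eta n/2}.$$
A ray which hits a scatterer with cosine $t$ would, if continued, reach depth at least $ct^2$ within a short distance. So a ray $\varepsilon$-close to a free ray with a tangency either passes within $C\varepsilon$ of that tangency, or is reflected with cosine at most $C\sqrt\varepsilon$. Hence $\operatorname{dist}(z,\mathcal S)\leq\varepsilon$ implies $\min(m_{-1},m_0)\leq C\sqrt\varepsilon$. This proves (1). Item (2) is Proposition \ref{tower}(b).
\end{proof}

\subsection{The billiard flow}
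\begin{lemma}\label{nonarith}
The lengths of the periodic trajectories in the tower do not lie in a cyclic subgroup of $\R$.
\end{lemma}
\begin{proof}
For a concatenation $w$ of words in $S$, let $L(w)$ be the length of one period of the trajectory which repeats $w$. Fix $J\in S\setminus\{J_0\}$. Let $w=J_0^nJJ_0^n$, and let $\bar w$ be its time reversal. The trajectory repeating $w\bar w$ is determined by its itinerary, so it is symmetric about both ends of $w$, and is perpendicular to the scatterers there. By convexity, $L(w\bar w)/2$ is the least length of all polygons with word $w$. Hence
$$D_n:=L(wJ_0)-L(w\bar w)/2-L(J_0)\geq0.$$
Equality would force the trajectory repeating $wJ_0$ to share a side with $p_0$, which is impossible. By Lemma \ref{close}, in both trajectories the vertices at the ends of $w$ converge to a vertex of $p_0$ as $n\to\infty$, modulo the lattice. The length of a taut polygon with a given word is $1$-Lipschitz in each endpoint. So $0<D_n\to0$.
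\end{proof}

\begin{proof}[Proof of Theorem C]
The flow is the suspension of $T$ with roof $\tau$, which is bounded away from $0$ and $\infty$. By Abramov's formula, $h$ is the zero of $s\mapsto P(-s\tau)$, and measures of maximal entropy correspond to equilibrium measures for $-h\tau$. Theorem A gives existence and uniqueness. We have $h>0$, since $S$ has at least two elements. The Bernoulli property follows from Lemma \ref{nonarith} and Proposition \ref{flow}.
\end{proof}

\subsection{Periodic orbits}
\begin{proof}[Proof of Theorem D]
Take a scheme for the constant potential $-h_*$. The zeta function of the tower is $1/(1-f(z))$, where $f(z)=\sum_Jz^{|J|}$. By (P4), $f$ converges on a disc of radius greater than $e^{-h_*}$. Since the tower has entropy $h_*$, we have $f(e^{-h_*})=1$. This root is simple, and by (P2) it is the only one with $|z|\leq e^{-h_*}$. So the tower has $e^{h_*n}(1+O(e^{-cn}))$ points of period $n$. They are all periodic points of $T$, and (P6) bounds the number of the others.

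Next take a scheme for $-h\tau$. By (P6) and the boundedness of $\tau$, the number of periodic orbits of length at most $L$ outside the tower is $O(e^{(h-c)L})$. Those in the tower are counted by Proposition \ref{flow}, which applies by (P4) and Lemma \ref{nonarith}.
\end{proof}

\section*{Appendix: computational proofs}

\subsection*{A1. Proof of Lemma \ref{inverse}}
Let $\xi$ be supported in a finite interval, and let $\delta_i=\Pi_i(\xi_{i+1}-\xi_i)/\tau_i$ be the variation of $e_i$. Differentiating the reflection law, we find that $g=\mathcal A\xi$ is given by
$$g_i=\delta_i-\delta_{i-1}+2(\delta_{i-1}\cdot\nn_i)\nn_i+2(e_{i-1}\cdot\mathcal K_i\xi_i)\nn_i-\lambda_i\mathcal K_i\xi_i\ \in e_i^\perp.$$
Summation by parts gives
$$-\sum_ig_i\cdot\xi_i=H(\xi):=\sum_i\tau_i|\delta_i|^2+\sum_i\lambda_i\mathcal K_i\xi_i\cdot\xi_i.$$
Set $y_i=|\Pi_i\xi_i|=|\Pi_{i-1}\xi_i|$. Then $|y_{i+1}-y_i|\leq\tau_i|\delta_i|$. Within $n_0$ steps of any vertex there is one with $\lambda_j\geq\lambda_*$ or $\xi_j=0$. Hence
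\begin{equation}\label{coercive}
\sum_iy_i^2\leq CH(\xi).
\end{equation}
Use $\ell^2$ norms, with $g$ restricted to the interval. Since $H(\xi)\leq\|g\|\|y\|$, we get $\|y\|+\|\delta\|\leq C\|g\|$. The normal component of $g_i$ gives $|e_i\cdot\mathcal K_i\xi_i|\leq|g_i|+|\delta_i|+|\delta_{i-1}|$. Also
$$\mathcal K_i\xi_i\cdot\xi_i\leq|\xi_i|\left(\|\mathcal K_i\|y_i+|e_i\cdot\mathcal K_i\xi_i|\right).$$
Thus $\|\xi\|\leq C\|g\|$. The constant depends on the $\mathcal K_i$ only through a lower bound for their eigenvalues and an upper bound for their condition numbers. So it is unaffected by adding $s_i\mathrm{Id}$.

The finite restrictions are square matrices, hence uniformly invertible. By weak limits, $\mathcal A$ is invertible on $\ell^2$. We finish with the Combes--Thomas argument. Conjugation by the weights $e^{c\min(|i-j|,l)}$ changes only the off-diagonal blocks, by $O(c)$ uniformly in $j$, $l$ and $(s_i)$. For small $c$ the conjugated operators are uniformly invertible. This gives the exponential decay, and hence the invertibility on $\ell^\infty$. \qed

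\subsection*{A2. Proof of Lemma \ref{flat}}
Suppose the lemma is false. Trigonometric polynomials are dense in $C^\infty(\mathbb T)$, so the restriction of $G_x$ to any finite-dimensional subspace is flat at $0$, i.e., has zero Taylor series.

Suppose first that $G_x$ is attached to a grazing vertex $j$. Deleting this vertex gives a trajectory $\hat x$ with a side tangent to $B_j$. Deleting it from $x(\omega)$ gives a polygon which solves the equations for $\hat x(\omega)$ up to $O(|G_x(\omega)|)$, and whose new side is within $O(|G_x(\omega)|)$ of a tangency. By Lemma \ref{inverse}, $|G_{\hat x}|\leq C|G_x|$ near $0$, so $G_{\hat x}$ is flat as well. Hence we may assume that side $0$ is tangent to a third scatterer at $q_*=(1-u)q_0+uq_1$.

Let $a\leq0<b$ be the nearest indices with $\lambda_a,\lambda_b>0$. The trajectory is straight between $q_a$ and $q_b$. No two points of this segment are congruent modulo the lattice, for otherwise the whole line would avoid $\{F<0\}$. So there is $\psi\in C^\infty(\mathbb T)$ with $\psi(q_*)=1$ which vanishes near $q_a,\dots,q_b$. Fix $\rho\in C_c^\infty(\R^d)$ equal to $|y|^2/2$ on the unit ball, and for small $r>0$ set
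$$\omega_r(q)=r^2\sum_{q'}\rho\left((q-q')/r\right),$$
where $q'$ runs over the lattice translates of $q_a$ and $q_b$. Consider the equation
\begin{equation}\label{rescaled}
r^{-1}\mathcal R(r\xi,\ s\omega_r+tr\psi)=0.
\end{equation}
At $q=q_i+ry$, the function $r^{-1}\nabla\omega_r(q)$ is a sum of boundedly many translates of $\nabla\rho(y)$. So near the origin all derivatives of the left side of \eqref{rescaled} in $(\xi,s,t)$ are bounded uniformly in $r$. Its $\xi$-derivative at the origin is $\mathcal A$. Therefore \eqref{rescaled} has a solution for $(s,t)$ in a neighborhood of $0$ independent of $r$. This solution and the function
$$\Gamma_r(s,t)=r^{-1}G_x(s\omega_r+tr\psi)$$
computed from it have all derivatives bounded uniformly in $r$.

Fix $i$ and let $r\to0$. If $q_i$ is congruent to $q_a$ or $q_b$, then $r^{-1}\nabla\omega_r(q_i+ry)=y$ for $|y|\leq1$. Otherwise this expression vanishes once $r$ is small. Hence \eqref{rescaled} converges, index by index, to
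$$\mathcal A_s\xi=tg,\qquad g=-\partial_\omega\mathcal R(0,0)\psi\in\ell^\infty.$$
Here $\mathcal A_s$ is $\mathcal A$ with $\mathcal K_i$ replaced by $\mathcal K_i+s|\nabla F(q_i)|^{-1}\mathrm{Id}$ at the vertices congruent to $q_a$ or $q_b$. Bounded solutions of this equation are unique. So $\Gamma_r(s,t)\to t\gamma(s)$ with all derivatives, where
$$\gamma(s)=1+\nabla F(q_*)\cdot\left((1-u)\xi^s_0+u\xi^s_1\right),\qquad\xi^s=\mathcal A_s^{-1}g.$$
Each $\Gamma_r$ is flat at the origin, so $\gamma$ is flat at $0$. By Lemma \ref{inverse}, $\gamma$ is real analytic on $[0,\infty)$. Hence $\gamma\equiv0$.

Now let $s\to\infty$. By Lemma \ref{inverse}, $\xi^s$ stays bounded. Since $\lambda_a,\lambda_b>0$, the tangential components of the equations at $a$ and $b$ give $\xi^s_a,\xi^s_b\to0$. For $a<i<b$ we have $g_i=0$, so Lemma \ref{inverse} on this interval gives $\xi^s_i\to0$. Thus $\gamma(s)\to1$, a contradiction. \qed

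\subsection*{A3. Proof of Lemma \ref{basin}}
Let $x$ be a taut polygon with vertices $0,\dots,n$ and $\lambda_i>0$ at the inner vertices. The form $H$ in A1 is the Hessian of the length in these vertices. Set
$$\Delta(x)=\frac1{\det H}\prod_{0<i<n}(\lambda_i/2)^2\prod_{0\leq i<n}\tau_i^{1-d}.$$
By \eqref{energy}, $x$ is determined by its word and endpoints. Let the endpoints vary on two hypersurfaces, and let $c_i$ be the cosine at vertex $i$. Up to normalization, the density of the Liouville measure in $(q_0,q_n)$ is the absolute determinant of the mixed Hessian of the length. For one side this equals $c_ic_{i+1}\tau_i^{1-d}$. Since $H$ is block tridiagonal, eliminating the inner vertices as in Hill's formula \cite{BoT} gives
\begin{equation}\label{hill}
d\mu_L=c_0c_n\Delta(x)\,dq_0\,dq_n.
\end{equation}

Let $x$ be a trajectory. By \eqref{coercive}, the Schur complement of $H$ at an inner vertex $j$ is at least $c|\Pi_j\xi_j|^2+c\lambda_j|\xi_j|^2$. The form $|\Pi_j\xi_j|^2$ on $\nn_j^\perp$ has $d-2$ eigenvalues equal to $1$, so the determinant of this complement is at least $c\lambda_j$. Hence
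\begin{equation}\label{submult}
\Delta(x)\leq C\lambda_j\,\Delta(x|_{[0,j]})\,\Delta(x|_{[j,n]}).
\end{equation}

Suppose all cosines of $x$ are at least $\varepsilon$, and $n$ is large. Move its endpoints along the scatterers by at most $(\varepsilon/n)^{10}$. By \eqref{energy}, all vertices and directions of the taut polygon move by $O(\varepsilon^4/n^5)$. Since $H\geq c\varepsilon$, the value of $\Delta$ changes by a factor of at most $2$. Call these polygons the \emph{tube} of $x$. By \eqref{hill}, their initial vectors have measure at least
\begin{equation}\label{tube}
(\varepsilon/n)^C\Delta(x).
\end{equation}

Let $Z_n=\sum_{|w|=n}\sup\Delta(x)$, where the supremum is over regular trajectories with word $w$, and let $Z_0=1$.

\begin{sublemma}
$\lim_{n\to\infty}(1/n)\log Z_n\leq0$.
\end{sublemma}
\begin{proof}
By \eqref{submult} the limit $b$ exists and is less than $\infty$. Suppose $b>0$. Fix $\delta>0$ and set $\varepsilon=e^{-\delta n}$. For each $w$ choose $x_w$ attaining at least half of the supremum. By \eqref{submult}, the words for which $x_w$ has an inner cosine below $\varepsilon$ contribute at most $C\varepsilon\sum_jZ_jZ_{n-j}=e^{(b-\delta+o(1))n}$.

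For the other words, remove the first and last sides of $x_w$, and keep for each resulting word a representative with the largest $\Delta$. This costs a constant factor. The tubes of the representatives have disjoint sets of initial vectors. Indeed, two polygons with the same initial vector agree until their words first differ. At that moment one is reflected with cosine at least $\varepsilon/2$ from a scatterer which the other crosses, to depth at least $c\varepsilon^2$. This is impossible, because the latter is within $O(\varepsilon^4/n^5)$ of a trajectory. By \eqref{tube}, these words contribute at most $C(n/\varepsilon)^C$. Hence $b\leq\max\{b-\delta,C\delta\}$, which is false for small $\delta$.
\end{proof}

Let $k$ be large, and $\Delta_k=\Delta(p|_{[-k,0]})$. The polygons in the tube of $p|_{[-k,0]}$ are trajectories with margins bounded below independently of $k$. Let $U_k\subset M$ be the set of their outgoing vectors at time $0$. By \eqref{tube}, $\mu_L(U_k)\geq ck^{-C}\Delta_k$. We claim that for all $i\geq0$ and small $\varepsilon$,
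\begin{equation}\label{bad}
\mu_L\{z\in U_k\colon m_i\leq\varepsilon\}\leq C\sqrt\varepsilon\,\Delta_k(Z_i+Z_{i+1}).
\end{equation}
For the event $\lambda_j\leq\varepsilon$, $j\geq1$, apply \eqref{hill} on $[-k,j]$ and \eqref{submult} at the vertex $0$, and sum over words. This gives the bound $C\varepsilon\Delta_kZ_j$. If side $i$ misses a third scatterer by at most $\varepsilon$, it crosses the parallel hypersurface at distance $2\varepsilon$ with cosine at most $C\sqrt\varepsilon$. Stop the trajectory there, so that its last side has length at least $\tau_{\min}/2$, and apply \eqref{submult} at the vertices $0$ and $i$. This gives $C\sqrt\varepsilon\,\Delta_kZ_i$, and proves \eqref{bad}.

By \eqref{bad} and the Sublemma, the points of $U_k$ with $m_i\leq\vartheta^{k+i}$ for some $i\geq0$ have measure at most $C\vartheta^{k/2}\Delta_k$. For large $k$ this is less than $\mu_L(U_k)$. Let $z$ be any other point of $U_k$, and consider the sequence which follows $p$ on $(-\infty,0]$ and $z$ on $[-k,\infty)$. Apply Lemma \ref{close} to a taut polygon for it, comparing with $p$ at the sides $i\leq-k/2$ and with $z$ at the others. All its margins are positive. Hence $p\to z$. \qed

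\end{document}
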